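\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\renewcommand{\a}{\mathbf a}
\newcommand{\ahom}{\overline{\mathbf a}}
\newcommand{\g}{\mathbf g}
\newcommand{\cu}{\square}
\newcommand{\Lg}{\mathsf L}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}

\begin{document}

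\title[Gaussian concentration and surface energy]{Gaussian concentration and surface energy of the subadditive quantities in elliptic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet and Neumann energies of a cube of side $R$ for a uniformly elliptic scalar equation whose random coefficients have a finite range of dependence. In every dimension $d\ge2$ and for every ellipticity ratio, we show that these energies concentrate around their means on the scale $R^{-d/2}$, with Gaussian tails, and satisfy a joint central limit theorem. Their means equal the homogenized energy plus a surface term of order $R^{-1}$, up to an error $R^{-2}\log^C R$. In particular, the convergence rate of Armstrong, Kuusi and Mourrat holds at its endpoint. The main tool is a polynomial extrapolation which reduces a finitely dependent field to fields made of independent blocks, where Talagrand's inequality applies.
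\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the two energies on which the variational approach to stochastic homogenization is built. We split their deviation from the homogenized limit into a deterministic surface term and a random bulk term, and we find the exact order of each. The proof applies a concentration inequality for product measures to coefficient fields which need not have any product structure.

\subsection{Motivation and informal summary of results}

Let $\a$ be a stationary, symmetric, uniformly elliptic random field with unit range of dependence. To the equation $-\nabla\cdot\a\nabla u=0$ and a cube $\cu$ of side $R$ one attaches a Dirichlet energy $\nu(\cu,p)$, going back to Dal Maso and Modica~\cite{DM}, and a Neumann energy $\mu(\cu,q)$, introduced by Armstrong and Smart~\cite{AS}. Armstrong, Kuusi and Mourrat~\cite[Theorem 1.1]{AKM1} proved that, for each $\alpha<\frac1d$ and all $\lambda\in\R$,
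\begin{equation}\label{e.AKM}
\begin{aligned}
\log\E\exp\bigl(\lambda|p|^{-2}|\cu|^\alpha\,\bigl|\nu(\cu,p)-\tfrac12p\cdot\ahom p\bigr|\bigr)&\le C_\alpha(1+\lambda^2),\\
\log\E\exp\bigl(\lambda|q|^{-2}|\cu|^\alpha\,\bigl|\mu(\cu,q)+\tfrac12q\cdot\ahom^{-1}q\bigr|\bigr)&\le C_\alpha(1+\lambda^2),
\end{aligned}
\end{equation}
where $\ahom$ is the homogenized matrix. They explained that a boundary layer should rule out $\alpha>\frac1d$. Their argument controls the fluctuations by the bias, so it does not reach the central limit exponent $\frac12$ even after centering.

Most later progress avoided the boundary. Optimal estimates and central limit theorems for smooth averages of the whole-space corrector were obtained in~\cite{AKM2,GO2}; see also~\cite{AK}. For periodic boundary conditions, the energy is known to be asymptotically normal for independent conductances~\cite{Ro,GN} and under finite range of dependence~\cite{Fi}.

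Less is known about $\nu$ and $\mu$ themselves. Cutting off the corrector near $\partial\cu$ shows that the errors in~\eqref{e.AKM} are $O(R^{-1})$, with a logarithmic loss if $d=2$, but does not resolve the fluctuations. Biskup, Salvi and Wolff~\cite{BSW} proved a central limit theorem for the lattice version of $\nu$, for independent conductances of small contrast. Bella, Fischer, Josien and Raithel~\cite{BFJR1} describe the picture of a bias of order $R^{-1}$ and fluctuations of order $R^{-d/2}$. For $d\ge3$ and H\"older coefficients with a spectral gap, they prove nearly optimal decay of the half-space boundary layer. They deduce the rate $R^{-\min\{d/2,2\}+\varepsilon}$, with stretched exponential tails, for an interior modification of the Dirichlet formula. Under the same hypotheses they prove gradient bounds in convex polytopes~\cite{BFJR2}, which are the input that the spectral gap needs in order to bound the variance of~$\nu$.

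Under the hypotheses of~\cite{AKM1} alone, we prove that, for integer $R$ and $|p|\le1$,
\[
\nu\bigl((0,R)^d,p\bigr)=\frac12p\cdot\ahom p+\frac1{2R}\,p\cdot\mathbf bp+R^{-d/2}\mathcal N_R+O\bigl(R^{-2}\log^C(2+R)\bigr).
\]
Here the matrix $\mathbf b$ and the last term are deterministic, while $\mathcal N_R$ is centered, has Gaussian tails uniformly in $R$, and converges in law to a normal variable. A similar expansion holds for~$\mu$. We are not aware of an earlier proof of the Gaussian bound or of the expansion of the mean, even for the random checkerboard.

Several ingredients are borrowed. Regularization by a massive term is classical~\cite{Y,GO1}, and related decompositions over scales appear in~\cite{GO2,Mo,Fi}. Combining sensitivity estimates with deterministic elliptic regularity comes from~\cite{NS,GO1}. Section~\ref{s.mean} uses the corrector bounds of~\cite{AKM2}, the homogenization commutator of~\cite{DGO,GO2}, and a duality argument familiar from periodic homogenization~\cite{Su}. The combinatorial identity in Lemma~\ref{l.extrap} is known in complexity theory: it is the symmetrization of Minsky and Papert~\cite{MP} followed by interpolation at perfect squares, as in \v Spalek~\cite{Sp}. What appears to be new is its use to pass from product measures to finitely dependent fields. We rely on the De Giorgi--Nash estimate, so, unlike~\cite{AKM1}, our proof is limited to scalar equations.

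\subsection{Assumptions}

Fix $d\ge2$ and $\Lambda>1$. Let $\Omega$ be the set of measurable maps $\a$ from $\R^d$ to the symmetric matrices with eigenvalues in $[1,\Lambda]$. For a Borel set $U$, let $\F(U)$ be the $\sigma$-algebra generated by the integrals $\int_U\a\varphi$ with $\varphi\in C_c^\infty(\R^d)$. We are given a probability measure $\P$ on $(\Omega,\F(\R^d))$, with expectation $\E$, such that
\begin{enumerate}
\item[(P1)] $\P$ is invariant under translations by $\Z^d$;
\item[(P2)] $\F(U)$ and $\F(V)$ are independent whenever $\dist(U,V)\ge1$.
\end{enumerate}
Every translate of $\P$ by a vector of $\R^d$ satisfies the same assumptions.

\subsection{Notation}

Cubes are open and parallel to the axes, and $\mathcal C$ is the family of cubes of side at least one. The side of $\cu$ is always called $R$, and $\N=\{1,2,\dots\}$. The mean of $f$ over $U$ is $(f)_U$, and $\|f\|_U$ is the unnormalized $L^2(U)$ norm. We abbreviate $\|f\|=\|f\|_\cu$. Constants $C,c>0$ depend only on $(d,\Lambda)$, unless a subscript shows a further dependence. The symbol $\Lg_r$ stands for $C\log^C(2+r)$. Like $C$, it may change at each occurrence.

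\subsection{Subadditive quantities and main results}

For $\cu\in\mathcal C$ and $p,q\in\R^d$, set
\begin{align*}
\nu(\cu,p)&:=\min_{v\in H^1_0(\cu)}\frac1{|\cu|}\int_\cu\tfrac12(p+\nabla v)\cdot\a(p+\nabla v),\\
\mu(\cu,q)&:=\min_{u\in H^1(\cu)}\frac1{|\cu|}\int_\cu\bigl(\tfrac12\nabla u\cdot\a\nabla u-q\cdot\nabla u\bigr).
\end{align*}
The symmetric matrix $\ahom$ is determined by $\frac12p\cdot\ahom p=\lim_{|\cu|\to\infty}\E\,\nu(\cu,p)$. Its eigenvalues lie in $[1,\Lambda]$.

Our first result raises the exponent for the fluctuations from $\alpha<\frac1d$ to $\frac12$, with no loss of stochastic integrability.

\begin{theorem}[Gaussian concentration on the central limit scale]\label{t.conc}
There exists $C(d,\Lambda)<\infty$ such that, for all $\cu\in\mathcal C$, $p,q\in\R^d\setminus\{0\}$ and $\lambda\in\R$,
\begin{align*}
\log\E\exp\bigl(\lambda|p|^{-2}|\cu|^{1/2}(\nu(\cu,p)-\E\,\nu(\cu,p))\bigr)&\le C\lambda^2,\\
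\log\E\exp\bigl(\lambda|q|^{-2}|\cu|^{1/2}(\mu(\cu,q)-\E\,\mu(\cu,q))\bigr)&\le C\lambda^2.
\end{align*}
\end{theorem}

The second result identifies the contribution of the boundary layer. The expansion is stated for lattice cubes because $\P$ is only $\Z^d$-stationary.

\begin{theorem}[Surface energy]\label{t.surface}
There are nonnegative symmetric matrices $\mathbf b,\mathbf b_*$, of norm at most $C(d,\Lambda)$, such that for all $R\in\N$ and $p,q\in\R^d$,
\begin{equation}\label{e.surface}
\begin{aligned}
\Bigl|\E\,\nu((0,R)^d,p)-\frac12p\cdot\ahom p-\frac{p\cdot\mathbf bp}{2R}\Bigr|&\le\Lg_RR^{-2}|p|^2,\\
\Bigl|\E\,\mu((0,R)^d,q)+\frac12q\cdot\ahom^{-1}q+\frac{q\cdot\mathbf b_*q}{2R}\Bigr|&\le\Lg_RR^{-2}|q|^2.
\end{aligned}
\end{equation}
If $p\cdot\mathbf bp=0$, then $\E\,\nu((0,R)^d,p)=\frac12p\cdot\ahom p$ for every $R\in\N$, and likewise for $\mathbf b_*$ and $\mu$. Moreover, for every $\cu\in\mathcal C$,
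\begin{equation}\label{e.bias}
\bigl|\E\,\nu(\cu,p)-\tfrac12p\cdot\ahom p\bigr|+\bigl|\E\,\mu(\cu,q)+\tfrac12q\cdot\ahom^{-1}q\bigr|\le C(|p|^2+|q|^2)\,|\cu|^{-1/d}.
\end{equation}
\end{theorem}

Since $\frac1d\le\frac12$, Theorem~\ref{t.conc} and~\eqref{e.bias} immediately give the endpoint of~\eqref{e.AKM}. There is no logarithmic correction when $d=2$.

\begin{corollary}\label{c.endpoint}
Both estimates in~\eqref{e.AKM} hold with $\alpha=\frac1d$.
\end{corollary}

Finally, the leading fluctuation does not depend on the boundary condition.

\begin{theorem}[Joint central limit theorem]\label{t.clt}
For each $p\in\R^d$ there is a centered, possibly degenerate, normal variable $\mathcal N$ such that, as $|\cu|\to\infty$,
\[
|\cu|^{1/2}\bigl(\nu(\cu,p)-\E\,\nu(\cu,p),\ \mu(\cu,\ahom p)-\E\,\mu(\cu,\ahom p)\bigr)\longrightarrow(\mathcal N,\mathcal N)\quad\text{in law.}
\]
\end{theorem}

For the random checkerboard, $\mathbf b$ is positive definite and $\mathcal N$ is nondegenerate for $p\ne0$ (Remark~\ref{r.sharp}). Hence the exponents $\frac12$ and $\frac1d$, and the Gaussian tails in Theorem~\ref{t.conc}, cannot be improved. We have not tried to optimize the power of the logarithm in~\eqref{e.surface}.

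\subsection{Outline of the paper}

In Section~\ref{s.massive} we add a massive term and write each energy as an integral over length scales of sums of nearly local quantities. Section~\ref{s.mean} bounds the expectations of these quantities. Section~\ref{s.extrap} bounds their fluctuations by extrapolation from product measures. We integrate over scales in Section~\ref{s.conc} to prove Theorems~\ref{t.conc} and~\ref{t.clt}. Theorem~\ref{t.surface} is proved in Section~\ref{s.surface}, which uses only Sections~\ref{s.massive} and~\ref{s.mean}.

\section{Properties of the massive energies}\label{s.massive}

By homogeneity, we fix $|p|\le1$ and take $q=\ahom p$. We treat both boundary conditions at once. In the \emph{Dirichlet case} $H:=H^1_0(\cu)$, and in the \emph{Neumann case} $H:=\{v\in H^1(\cu):(v)_\cu=0\}$. This section is deterministic. In it, $\ahom$ may be any constant symmetric matrix with eigenvalues in $[1,\Lambda]$, held fixed when $\a$ varies.

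For $s\in[1,\infty]$, define
\[
E_s:=\min_{v\in H}\int_\cu\mathcal E_s[v],\qquad \mathcal E_s[v]:=\tfrac12(p+\nabla v)\cdot\a(p+\nabla v)-\ahom p\cdot\nabla v+\tfrac12s^{-2}v^2 .
\]
Then $E_\infty=|\cu|\,\nu(\cu,p)$ in the Dirichlet case, and $E_\infty=|\cu|(\mu(\cu,\ahom p)+p\cdot\ahom p)$ in the Neumann case. Let $v_s$ be the minimizer, and put
\[
\Xi_s:=(\a-\ahom)(p+\nabla v_s),\qquad \B_\a(w,\xi):=\int_\cu\bigl(\nabla w\cdot\a\nabla\xi+s^{-2}w\xi\bigr).
\]
The first variation can be written in two equivalent ways: for $\xi\in H$,
\begin{equation}\label{e.EL}
\B_\a(v_s,\xi)=-\int_\cu(\a-\ahom)p\cdot\nabla\xi,\qquad \B_{\ahom}(v_s,\xi)=-\int_\cu\Xi_s\cdot\nabla\xi .
\end{equation}
In the Neumann case this also holds for constant $\xi$, hence for all $\xi\in H^1(\cu)$. Throughout the paper we write
\[
r:=s\wedge R,\qquad [w]_U^2:=\|\nabla w\|_U^2+r^{-2}\|w\|_U^2 .
\]
By the Poincar\'e inequality, $c[w]_\cu^2\le\B_\a(w,w)\le C[w]_\cu^2$ on $H$. In particular $[v_s]_\cu^2+|E_s|\le CR^d$.

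\begin{lemma}\label{l.apriori}
There exists $\gamma(d,\Lambda)\in(0,1)$ such that the following hold.
\begin{enumerate}
\item[(i)] For $x\in\R^d$ and $t\ge1$, we have $[v_s]^2_{\cu\cap B_t(x)}\le Ct^d(1+r/t)^{2-2\gamma}$.
\item[(ii)] Let $v_s$ and $v_s'$ be the minimizers for $(\cu,\a)$ and $(\cu',\a')$, where both cubes have side at least $s$. Suppose that $\cu\cap B_\rho(x)=\cu'\cap B_\rho(x)$ and that $\a=\a'$ on this set. Suppose also that the boundary conditions are of the same type, or that $B_\rho(x)\subseteq\cu$. Then
\[
[v_s-v_s']^2_{\cu\cap B_{\rho/2}(x)}\le Cs^de^{-c\rho/s}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We start with (i) for $t=r$. If $s\ge R$, this is the global bound. If $s<R$, test~\eqref{e.EL} with $\omega v_s$, where $\omega=\exp(-c|\cdot-x|/s)$. For small $c$, Young's inequality gives
\[
\int_\cu\omega\,(|\nabla v_s|^2+s^{-2}v_s^2)\le C\int_\cu\omega\le Cs^d.
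\]
The case $t\ge r$ follows by covering.

For $t<r$, extend $v_s$ to $\R^d$ by repeated reflection in the faces, odd in the Dirichlet case and even in the Neumann case. The extension $v$ solves $-\nabla\cdot\tilde\a\nabla v+s^{-2}v=\nabla\cdot F$ in $\R^d$, with $\tilde\a\in\Omega$ and $|F|\le C$. By the case $t=r$, the function $r^{-1}v(r\,\cdot)$ has $L^2$ norm at most $C$ on each unit ball. The De Giorgi--Nash estimate~\cite[Theorem 8.24]{GT} bounds its $C^{0,\gamma}$ norm by $C$. Thus $|v|\le Cr$, and the oscillation of $v$ on $B_{2t}(x)$ is at most $Cr^{1-\gamma}t^\gamma$. The Caccioppoli inequality now gives (i).

For (ii), let $w=v_s-v_s'$ and $I(t)=[w]^2_{\cu\cap B_t(x)}$. If $t+s\le\rho$, test both equations with $\eta w$, where $\eta$ is a cutoff between $B_t(x)$ and $B_{t+s}(x)$. This gives $I(t)\le C(I(t+s)-I(t))$, that is, $I(t)\le\frac C{C+1}I(t+s)$. Iterate, and use the bound $I(\rho)\le C(\rho+s)^d$ from (i).
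\end{proof}

A \emph{cell} is a cube $Q\subseteq\cu$ with side in $[r/2,r]$. To a cell we attach the three quantities
\begin{gather*}
V_s(Q):=\int_Q\mathcal E_s[v_s],\qquad X_s(Q):=r^{-2}\|v_s\|_Q^2,\\
Y_s(Q):=\sup\Bigl\{\Bigl(\int_Q\Xi_s\cdot\psi\Bigr)^2:\ \psi\in H^1(Q;\R^d),\ \|\psi\|_Q^2+r^2\|\nabla\psi\|_Q^2\le1\Bigr\}.
\end{gather*}
The last one is the square of a Hilbert norm of $\Xi_s$, and is at most $\|\Xi_s\|_Q^2$. Partition $\cu$ into $\lceil R/r\rceil^d$ equal cells, and let $X_s$ and $Y_s$ be the sums of $X_s(Q)$ and $Y_s(Q)$ over this partition.

These quantities can be localized. Let $Z$ be one of $V_s(Q),X_s(Q),Y_s(Q)$, and let $x$ be the center of $Q$. For $L\ge r$, choose a subcube of $\cu$ of side $L\wedge R$ which contains $\cu\cap(x+(-L/2,L/2)^d)$. Let $Z^L$ be the quantity $Z$ computed with this subcube in place of $\cu$. The value of $r$ is unchanged, and $Z^L$ depends only on the coefficients in $x+[-L,L]^d$. If $L\ge R$, then $Z^L=Z$. If $2\sqrt d\,r\le L<R$, then $r=s$, and Lemma~\ref{l.apriori} gives $|Z-Z^L|\le Cr^de^{-cL/r}$. Hence, for a sufficiently large $C_0(d,\Lambda)$,
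\begin{equation}\label{e.loc}
|Z|\le Cr^d,\qquad\text{and}\qquad|Z-Z^L|\le CL^{-d}\quad\text{for all }L\ge L_0:=C_0r\log(2+r).
\end{equation}

We also need $H^2$ regularity for constant coefficients. If $w\in H$ solves $-\nabla\cdot\ahom\nabla w=f\in L^2(\cu)$ with the homogeneous Dirichlet or conormal boundary condition, then
\begin{equation}\label{e.H2}
\|\nabla^2w\|\le C\|f\|.
\end{equation}
After a linear change of variables, this is the estimate for the Laplacian in a convex domain~\cite[Sections 3.1 and 3.2]{Gr}.

\begin{lemma}[Decomposition over scales]\label{l.scales}
The map $s\mapsto\|v_s\|$ is nondecreasing, and for $1\le t\le t'\le\infty$,
\begin{equation}\label{e.scales}
E_t-E_{t'}=\int_t^{t'}\|v_s\|^2\,\frac{ds}{s^3}=\int_t^{t'}(s\wedge R)^2X_s\,\frac{ds}{s^3}.
\end{equation}
Moreover, for $1\le s\le R$,
\begin{equation}\label{e.remainder}
0\le E_s-E_\infty\le CY_s .
\end{equation}
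\end{lemma}

\begin{proof}
For $s<s'$, using each minimizer as a competitor in the other problem gives
\[
\tfrac12(s^{-2}-s'^{-2})\|v_s\|^2\le E_s-E_{s'}\le\tfrac12(s^{-2}-s'^{-2})\|v_{s'}\|^2.
\]
This proves the monotonicity. It also proves~\eqref{e.scales}, by Riemann sums in the variable $s^{-2}$.

Let $s\le R$ and $w=v_\infty-v_s$. Subtracting the equations for $v_\infty$ and $v_s$, and expanding the energy around $v_\infty$, we find
\[
\int_\cu\nabla w\cdot\a\nabla w=s^{-2}\int_\cu v_sw,\qquad 2(E_s-E_\infty)=s^{-2}\|v_s\|^2+\int_\cu\nabla w\cdot\a\nabla w .
\]
Given $f\in H$, let $\bar w$ minimize $\int_\cu(\nabla\bar w\cdot\ahom\nabla\bar w+s^{-2}(f-\bar w)^2)$ over $H$. By~\eqref{e.H2} and comparison with the competitors $0$ and $f$,
\[
\|\nabla\bar w\|+s\|\nabla^2\bar w\|\le \|\nabla\bar w\|+Cs^{-1}\|f-\bar w\|\le C\min\{s^{-1}\|f\|,\|\nabla f\|\}.
\]
By~\eqref{e.EL} and the Cauchy--Schwarz inequality over cells,
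\[
s^{-2}\int_\cu fv_s=\B_{\ahom}(v_s,\bar w)=-\int_\cu\Xi_s\cdot\nabla\bar w\le CY_s^{1/2}\min\{s^{-1}\|f\|,\|\nabla f\|\}.
\]
The choices $f=v_s$ and $f=w$ give $s^{-2}\|v_s\|^2+\|\nabla w\|^2\le CY_s$, and~\eqref{e.remainder} follows.
\end{proof}

The next estimate compares two arbitrary coefficient fields. It is important that the weight $f_\a$ depends on only one of them.

\begin{lemma}[Sensitivity]\label{l.sens}
Let $Z$ be $X_s(Q)$ or $Y_s(Q)$. For each $\a\in\Omega$ there is $f_\a\in L^2(\cu;\R^d)$, with $\|f_\a\|\le C$, such that for every $\a'\in\Omega$,
\[
Z(\a)^{1/2}-Z(\a')^{1/2}\le\int_\cu f_\a\cdot(\a-\a')\bigl(p+\nabla v_s(\a')\bigr).
\]
\end{lemma}

\begin{proof}
Choose a dual element which attains the norm $Z(\a)^{1/2}$. This gives $h$ and $\psi$, one of which is zero, with $\|h\|_Q+\|\psi\|_Q\le1$, such that
\[
\mathcal L(\a'):=\int_Q\Bigl(r^{-1}h\,v_s(\a')+\psi\cdot(\a'-\ahom)(p+\nabla v_s(\a'))\Bigr)\le Z(\a')^{1/2}
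\]
for all $\a'$, with equality at $\a'=\a$. Let $w\in H$ solve
\[
\B_\a(w,\xi)=\int_Q\bigl(r^{-1}h\xi+\psi\cdot(\a-\ahom)\nabla\xi\bigr)\qquad\text{for all }\xi\in H.
\]
Then $\|\nabla w\|\le C$. Put $D=(\a-\a')(p+\nabla v_s(\a'))$. By~\eqref{e.EL}, $\B_\a(v_s(\a)-v_s(\a'),w)=-\int_\cu D\cdot\nabla w$. Therefore $\mathcal L(\a)-\mathcal L(\a')=\int_\cu(\psi\mathbf 1_Q-\nabla w)\cdot D$, and we take $f_\a=\psi\mathbf 1_Q-\nabla w$.
\end{proof}

\section{Expected size of the local quantities}\label{s.mean}

From now on $\ahom$ is the homogenized matrix. In this section we show that, on average, the deterministic bound in~\eqref{e.loc} improves by a factor $r^{-2}$.

\begin{proposition}\label{p.mean}
For every $\cu\in\mathcal C$, $s\in[1,\infty]$ and cell $Q$,
\[
\E[X_s(Q)+Y_s(Q)]\le\Lg_r\,r^{d-2}.
\]
\end{proposition}

Let $\phi_i$ be the corrector in the direction $e_i$, and put $\g_i:=\a(e_i+\nabla\phi_i)-\ahom e_i$. The fields $\nabla\phi_i$ and $\g_i$ are $\Z^d$-stationary, $\nabla\cdot\g_i=0$, and (see~\cite{JKO})
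\begin{equation}\label{e.meanzero}
\E\int_{(0,1)^d}\nabla\phi_i=\E\int_{(0,1)^d}\g_i=0,\qquad\E\int_{(0,1)^d}\g_i\cdot\nabla\phi_j=0.
\end{equation}
Let $\Phi_t$ be the heat kernel of $\partial_t-\nabla\cdot\ahom\nabla$, and let $\|W\|_{\exp}:=\inf\{a>0:\E e^{|W|/a}\le2\}$, which is a norm. We use the following part of~\cite[Theorem 1]{AKM2}, applied to the translates of $\P$. For $F\in\{\nabla\phi_i,\g_i\}$, $x\in\R^d$ and $t\ge1$,
\begin{equation}\label{e.input}
\|F*\Phi_t(x)\|_{\exp}\le Ct^{-d/4},\qquad\bigl\|\,\|\phi_i-(\phi_i)_{B_4(x)}\|_{B_4(x)}\bigr\|_{\exp}\le C.
\end{equation}
We first derive a standard consequence in the form we need. Our convention is $(\nabla\cdot\sigma)_j=\sum_k\partial_k\sigma_{jk}$.

\begin{lemma}\label{l.corr}
For each $\cu\in\mathcal C$ there are a random variable $K\ge1$ with $\E K^4\le\Lg_R$, a choice of the additive constants in the $\phi_i$, and skew-symmetric matrix fields $\sigma_i$ with $\nabla\cdot\sigma_i=\g_i$ in $\cu$, such that
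\[
\|\phi_i\|_{L^\infty(\cu)}+\|\sigma_i\|_{L^\infty(\cu)}+\sup_{x\in\cu}\|\nabla\phi_i\|_{B_1(x)}\le K.
\]
\end{lemma}

\begin{proof}
We drop the index $i$. We claim that for $F\in\{\nabla\phi,\g\}$, $x\in\R^d$ and $t>0$,
\begin{equation}\label{e.heat}
\Bigl\|\sup_{B_1(x)}\bigl(|F*\Phi_t|+t^{1/2}|\nabla(F*\Phi_t)|\bigr)\Bigr\|_{\exp}\le Ct^{-1/2}(1\wedge t)^{\gamma/2}.
\end{equation}
For $t\ge2$, write $\Phi_t=\Phi_{t/2}*\Phi_{t/2}$ and use the first bound in~\eqref{e.input}, the triangle inequality and $d\ge2$. For $t<2$, let $\rho=1\wedge t^{1/2}$. The De Giorgi--Nash and Caccioppoli estimates, with the second bound in~\eqref{e.input}, give
\[
\Bigl\|\sup_{y\in B_1(x)}(|F|)_{B_\rho(y)}\Bigr\|_{\exp}\le C\rho^{\gamma-1}\qquad\text{for every }x.
\]
Then~\eqref{e.heat} follows from the Gaussian bounds on $\Phi_t$ and $\nabla\Phi_t$.

Write $D_j=(\ahom\nabla)_j$ and define
\[
\phi':=-\int_0^{R^2}\nabla\cdot\ahom(\nabla\phi*\Phi_t)\,dt,\qquad\sigma'_{jk}:=\int_0^{R^2}\bigl(D_j(\g*\Phi_t)_k-D_k(\g*\Phi_t)_j\bigr)\,dt .
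\]
By the heat equation, $\nabla(\phi-\phi')=\nabla\phi*\Phi_{R^2}$ and $\nabla\cdot\sigma'=\g-f$, where $f=\g*\Phi_{R^2}$. Take the origin at the center of $\cu$. Since $\nabla\cdot f=0$, the field
\[
\sigma''_{jk}(x):=\int_0^1t^{d-2}\bigl(f_j(tx)x_k-f_k(tx)x_j\bigr)\,dt
\]
satisfies $\nabla\cdot\sigma''=f$. Put $\sigma=\sigma'+\sigma''$, and normalize $\phi$ so that $\phi-\phi'$ vanishes at the origin. On $\cu$, both $|\phi-\phi'|$ and $|\sigma''|$ are bounded by $CR\sum_F\|F*\Phi_{R^2}\|_{L^\infty(\cu)}$.

By~\eqref{e.heat}, the suprema of $|\phi'|$, $|\sigma'|$ and $R|F*\Phi_{R^2}|$ over any unit ball have $\|\cdot\|_{\exp}$ norm at most $C\log(2+R)$. The local $L^2$ norms of $\nabla\phi$ are controlled by~\eqref{e.input} and the Caccioppoli inequality. Taking the maximum over $CR^d$ unit balls costs one more factor $C\log(2+R)$.
\end{proof}

We write $\phi=\sum p_i\phi_i$, and define $\g$ and $\sigma$ in the same way. If $Q\subseteq\cu$ is a cube, $\theta\in H^1(Q)$, and $\chi$ is Lipschitz and vanishes on $\partial Q$, then skew-symmetry gives
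\begin{equation}\label{e.skew}
\int_Q\chi\,\g_i\cdot\nabla\theta=-\int_Q\nabla\theta\cdot\sigma_i\nabla\chi .
\end{equation}

\begin{lemma}\label{l.comm}
Let $s\ge R^{1/2}$, and let $Q\subseteq\cu$ be a cube of side $h\in[1,s]$. For every $\psi\in H^1(Q;\R^d)$,
\begin{equation}\label{e.comm}
\Bigl|\int_Q\Xi_s\cdot\psi\Bigr|\le CK^2R^{d/2}\bigl(\|\nabla\psi\|_Q+h^{-1}\|\psi\|_Q\bigr).
\end{equation}
Moreover, $\|v_s\|\le CK^2R^{d/2}$.
\end{lemma}

\begin{proof}
Put $\theta=v_s-\phi$ and $A=KR^{(d-1)/2}$.

\step1 We show that
\begin{equation}\label{e.theta}
\|\nabla\theta\|+s^{-1}\|v_s\|\le CA.
\end{equation}
Let $\eta=1\wedge\dist(\cdot,\partial\cu)$ and $w=v_s-\eta\phi$. For either boundary condition, $w$ is admissible in~\eqref{e.EL}. Using $(\a-\ahom)p=\g-\a\nabla\phi$ and~\eqref{e.skew}, we get
\[
\B_\a(w,w)=\int_\cu\bigl(\a\nabla((1-\eta)\phi)-(1-\eta)\g+\sigma\nabla\eta\bigr)\cdot\nabla w-s^{-2}\int_\cu\eta\phi w .
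\]
The three vector fields in parentheses are supported in a boundary layer of unit width, so each has norm at most $CA$. Also $s^{-1}\|\eta\phi\|\le CA$, because $s\ge R^{1/2}$. Hence $\|\nabla w\|+s^{-1}\|w\|\le CA$, which gives~\eqref{e.theta}.

\step2 We prove~\eqref{e.comm}. By density we may take $\psi$ smooth. Set
\[
N=\|\nabla\psi\|_Q+h^{-1}\|\psi\|_Q,\qquad\Gamma=\{x\in Q:\dist(x,\partial Q)<1\},\qquad\chi=(1\wedge\dist(\cdot,\partial Q))\psi.
\]
The one-dimensional Sobolev inequality gives $\|\psi\|_\Gamma\le Ch^{1/2}N$. Since $|\Gamma|\le Ch^{d-1}$, it follows that
\[
\|\nabla\chi\|_Q\le Ch^{1/2}N,\qquad\|\nabla\chi\|_{L^1(Q)}\le Ch^{d/2}N,\qquad\|\chi\|_Q\le hN.
\]
We decompose $\Xi_s=(\g-\ahom\nabla\phi)+(\a-\ahom)\nabla\theta$. By~\eqref{e.theta}, $\|\Xi_s\|_\Gamma\le CA$, so replacing $\psi$ by $\chi$ in~\eqref{e.comm} costs at most $CAh^{1/2}N$. Next, $\g-\ahom\nabla\phi=\nabla\cdot(\sigma-\phi\ahom)$, so its integral against $\chi$ is at most $CKh^{d/2}N$ in absolute value.

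For the remaining term we use $(\a-\ahom)e_i=\g_i-\a\nabla\phi_i$, the identity~\eqref{e.skew}, and the equation $\nabla\cdot\a\nabla\theta=s^{-2}v_s$ tested with $\chi_i\phi_i\in H^1_0(Q)$. These give
\[
\int_Q\chi\cdot(\a-\ahom)\nabla\theta=\sum_i\int_Q\bigl(\nabla\theta\cdot(\phi_i\a-\sigma_i)\nabla\chi_i+s^{-2}v_s\phi_i\chi_i\bigr).
\]
The right side is at most $CKA(h^{1/2}+h/s)N$ in absolute value. Since $1\le h\le s\wedge R$, each of the three contributions is at most $CK^2R^{d/2}N$.

\step3 We bound $\|v_s\|$. By Lemma~\ref{l.scales} we may take $s=\infty$. Let $\bar w\in H$ solve $\B_{\ahom}(\bar w,\xi)=\int_\cu v_\infty\xi$ for all $\xi\in H$. By~\eqref{e.H2} and the Poincar\'e inequality, $\|\nabla^2\bar w\|+R^{-1}\|\nabla\bar w\|\le C\|v_\infty\|$. Now~\eqref{e.EL} and~\eqref{e.comm}, with $Q=\cu$, give
\[
\|v_\infty\|^2=-\int_\cu\Xi_\infty\cdot\nabla\bar w\le CK^2R^{d/2}\|v_\infty\|.\qedhere
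\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.mean}]
By the second bound in~\eqref{e.loc}, we may assume $R\le L_0$. By the first, we may assume that $r$ is so large that $r\ge2$ and $r^2\ge L_0$. Then Lemma~\ref{l.comm} applies to $Q$, and gives $X_s(Q)+Y_s(Q)\le CK^4R^dr^{-2}$. Take expectations and use $R\le\Lg_rr$.
\end{proof}

\section{The extrapolation argument}\label{s.extrap}

For a bounded random variable $W$, put $\Psi_W(\lambda):=\log\E\exp(\lambda(W-\E W))$. Given $\tau,b\ge0$, we write
\[
W\in\G(\tau,b)\quad\text{if}\quad\Psi_W(\lambda)\le\tau^2\lambda^2\ \text{ whenever }b|\lambda|\le1 .
\]
The goal of this section is the following estimate at a single scale.

\begin{proposition}\label{p.scale}
Let $\delta=\gamma/2$. For all $\cu\in\mathcal C$ and $s\in[1,\infty)$,
\[
X_s,\,Y_s\in\G(CR^{d/2}r^{-\delta},Cr^{2-\delta})\qquad\text{and}\qquad E_1\in\G(CR^{d/2},0).
\]
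\end{proposition}

\subsection{Rough sketch of the argument}

Let $Z$ be $X_s(Q)$ or $Y_s(Q)$, and suppose first that $\a$ consists of independent blocks. Lemmas~\ref{l.apriori} and~\ref{l.sens} then show that $Z^{1/2}$ fluctuates by at most $r^{1-\gamma}$. Its typical size is at most about $r^{d/2-1}$, by Proposition~\ref{p.mean}. So $Z$ fluctuates by about $r^{d/2-\gamma}$ at most, which beats the central limit scale by a power of $r$.

A general field can be cut into independent blocks by erasing it on a grid of corridors. This changes $Z$ by much more than its fluctuations. However, $Z$ is very nearly a polynomial of degree $O(\log r)$ in the variables that record which grids were erased. Its value when nothing is erased can therefore be recovered from its other values. The cost is a power of $\log r$, which the gain $r^{-\gamma}$ absorbs.

\subsection{Probabilistic preliminaries}

We use three elementary rules.
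\begin{enumerate}
\item[(G1)] If $|W|\le\tau$, then $W\in\G(\tau,0)$. If $W\in\G(\tau,b)$, then $\var W\le2\tau^2$, and $aW\in\G(|a|\tau,|a|b)$ for $a\in\R$.
\item[(G2)] If $W_i\in\G(\tau_i,b_i)$, then $\sum W_i\in\G(2\sum\tau_i,2\sum b_i)$. The same holds for integrals in place of sums.
\item[(G3)] Suppose that $N$ variables in $\G(\tau,b)$ can be split into $D$ families, each consisting of independent variables. Then their sum is in $\G(2\sqrt{DN}\,\tau,2Db)$.
\end{enumerate}
The first part of (G1) is Hoeffding's lemma, and the rest is immediate. For (G2), set $t_i=\frac12(\tau_i/\sum\tau_j+b_i/\sum b_j)$, with $0/0=0$, and use H\"older's inequality in the form $\Psi_{\sum W_i}(\lambda)\le\sum t_i\Psi_{W_i}(\lambda/t_i)$. Rule (G3) follows from (G2), since $\Psi$ is additive over independent variables.

We use Talagrand's convex distance inequality~\cite{Ta} in the following form; see~\cite[Corollary 4.7]{Le}. Let $F$ be a function of independent random elements $\omega_1,\dots,\omega_N$, with median $m$. Suppose that for every $\omega$ there is $a(\omega)\in[0,\infty)^N$, of Euclidean norm at most $\kappa$, such that $F(\omega)-F(\omega')\le\sum_ia_i(\omega)\mathbf 1_{\{\omega_i\ne\omega_i'\}}$ for all $\omega'$. Then
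\begin{equation}\label{e.Tal}
\P[|F-m|\ge t]\le4\exp(-t^2/4\kappa^2)\qquad\text{for all }t\ge0.
\end{equation}

\begin{lemma}\label{l.square}
Let $F\ge0$ be bounded, with median $m$. Suppose that~\eqref{e.Tal} holds and that $\E F^2\le A$, where $\kappa\ge2$ and $A\ge1$. Then $F^2\in\G(C\kappa\sqrt{A\log\kappa},\,C\kappa^2\log\kappa)$.
\end{lemma}

\begin{proof}
Write $F^2=2mF-m^2+W$, with $W=(F-m)^2$. We have $m^2\le2A$ and $\E W\le3A$. The Gaussian tail~\eqref{e.Tal} implies $F\in\G(C\kappa,0)$, so $2mF\in\G(C\kappa\sqrt A,0)$.

Let $T=100\kappa^2\log\kappa$ and $|\lambda|\le1/T$. Then
\[
\Psi_W(\lambda)\le\E[e^{\lambda W}-1-\lambda W]\le\lambda^2\E[W^2e^{W/T}].
\]
The event $\{W\le T\}$ contributes at most $3eTA$ to the last expectation. On $\{W>T\}$ we have
\[
W^2e^{W/T}\le C\kappa^4e^{W/(16\kappa^2)}\le C\kappa^4e^{-T/(8\kappa^2)}e^{3W/(16\kappa^2)}\le Ce^{3W/(16\kappa^2)},
\]
and the right side has expectation at most $C$ by~\eqref{e.Tal}. Thus $W\in\G(C\sqrt{TA},T)$, and (G2) finishes the proof.
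\end{proof}

\subsection{Erasing corridors}

Fix an integer $\ell\ge2$. For $j\in\Z/\ell\Z$, define the grid of corridors
\[
G_j:=\{x\in\R^d:\lfloor x_i\rfloor\equiv j\ (\mathrm{mod}\ \ell)\text{ for some }i\}.
\]
Its complement is a union of blocks of side $\ell-1$, at mutual distance at least one. For $S\subseteq\Z/\ell\Z$, let $\a^S$ equal $\Lambda I$ on $\bigcup_{j\in S}G_j$, and $\a$ elsewhere. The law of $\a^S(\ell\,\cdot)$ satisfies (P1) and (P2). Let $\ahom^S$ be its homogenized matrix. Note that $\a^\emptyset=\a$ and $\ahom^\emptyset=\ahom$.

We say that a function of $S$, with values in a vector space, has \emph{degree at most $n$} if it is a polynomial of degree at most $n$ in the variables $\mathbf 1_{\{j\in S\}}$. Each point lies in at most $d$ grids, and
\[
\Lambda I-\a^S(x)=(\Lambda I-\a(x))\prod_{j:\,x\in G_j}(1-\mathbf 1_{\{j\in S\}}).
\]
Hence $S\mapsto\a^S$ has degree at most $d$.

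\begin{lemma}\label{l.extrap}
Let $\ell=M^2$, with $M\ge2$ an integer. There are real numbers $(c_S)_{S\ne\emptyset}$, with $\sum|c_S|\le2M$, such that $P(\emptyset)=\sum_{S\ne\emptyset}c_SP(S)$ for every $P$ of degree less than $M$.
\end{lemma}

\begin{proof}
The average of a product of $n$ distinct variables over the sets $S$ of size $k$ is $\binom kn/\binom\ell n$. So the average of $P$ over these sets is $\bar P(k)$, for a polynomial $\bar P$ of degree less than $M$. The polynomial $t\mapsto\bar P(t^2)$ is even and has degree less than $2M$. Its central difference of order $2M$ therefore vanishes, which reads
\[
\bar P(0)=2\sum_{j=1}^M(-1)^{j-1}\binom{2M}{M+j}\binom{2M}M^{-1}\bar P(j^2).
\]
Each of the $M$ coefficients has absolute value at most $2$.
\end{proof}

Let $Z$ be $X_s(Q)$ or $Y_s(Q)$. We denote by $Z_S$ the same quantity with $(\a,\ahom)$ replaced by $(\a^S,\ahom^S)$.

\begin{lemma}\label{l.poly}
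Let $\vartheta=1-\Lambda^{-1}$. For every $\a\in\Omega$ and $n\in\N$, there is a function $P$ of degree at most $10dn$ such that $|Z_S-P(S)|\le CR^d\vartheta^n$ for all $S$. The constant does not depend on $\ell$.
\end{lemma}

\begin{proof}
Give $H$ the inner product $\B_{\Lambda I}$. Define an operator $T_S$ on $H$ and a vector $f_S\in H$ by
\[
\B_{\Lambda I}(T_Sw,\xi)=\int_\cu\nabla w\cdot(\Lambda I-\a^S)\nabla\xi,\qquad\B_{\Lambda I}(f_S,\xi)=-\int_\cu(\a^S-\ahom^S)p\cdot\nabla\xi .
\]
Then $T_S$ has degree at most $d$ and norm at most $\vartheta$, and $[f_S]_\cu\le CR^{d/2}$. By~\eqref{e.EL}, the minimizer for $(\a^S,\ahom^S)$ is
\begin{equation}\label{e.Neumann}
v_s^S=\sum_{k\ge0}T_S^kf_S.
\end{equation}
Keeping only the terms with $k<n$ makes an error of at most $CR^{d/2}\vartheta^n$ in the norm $[\,\cdot\,]_\cu$.

\step1 We approximate $\ahom^S$. Consider the Dirichlet case with $s=\infty$, on an arbitrary cube. Here $f_S$ does not involve $\ahom^S$, so it has degree at most $d$. The value of $\nu$ for the field $\a^S$ is the mean of $\frac12p\cdot\a^S(p+\nabla v_\infty^S)$ over the cube. By~\eqref{e.Neumann}, it is uniformly within $C\vartheta^n$ of a function of degree at most $d(n+1)\le2dn$. Such functions form a subspace of the finite-dimensional space of all functions of $S$. The same bound on the distance to this subspace thus holds after taking expectations and letting the cube grow. By polarization in $p$, there is a matrix-valued $\mathbf m$ of degree at most $2dn$ with $|\ahom^S-\mathbf m(S)|\le C\vartheta^n$ for all $S$.

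\step2 We return to the given $\cu$, $s$ and boundary condition. Replace $\ahom^S$ by $\mathbf m(S)$ in $f_S$, and truncate~\eqref{e.Neumann} to $k<n$. The result $\tilde v^S$ has degree at most $3dn$, and $\tilde\Xi^S:=(\a^S-\mathbf m(S))(p+\nabla\tilde v^S)$ has degree at most $5dn$. With $\Xi_s^S=(\a^S-\ahom^S)(p+\nabla v_s^S)$, we have
\[
[v_s^S-\tilde v^S]_\cu+\|\Xi_s^S-\tilde\Xi^S\|\le CR^{d/2}\vartheta^n,\qquad[v_s^S]_\cu+\|\Xi_s^S\|\le CR^{d/2}.
\]
Now $Z_S$ is the value at $v_s^S$ or $\Xi_s^S$ of a nonnegative quadratic form. This form does not depend on $S$, and is bounded by the square of the corresponding norm. Its value at $\tilde v^S$ or $\tilde\Xi^S$ is the required $P(S)$.
\end{proof}

\subsection{Concentration at a single scale}

We first treat one cell, and then sum over the partition.

\begin{lemma}\label{l.cell}
For every $\cu\in\mathcal C$, $s\in[1,\infty)$ and cell $Q$,
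\[
X_s(Q),\,Y_s(Q)\in\G\bigl(\Lg_r\,r^{d/2-\gamma},\ \Lg_r\,r^{2-2\gamma}\bigr).
\]
\end{lemma}

\begin{proof}
Let $Z$ be one of the two quantities. By~\eqref{e.loc}, (G1) and (G2), we may assume $R\le L_0$. Choose $n=\lceil C\log(2+r)\rceil$ so that $nR^d\vartheta^n\le1$, and set $M=10dn+1$ and $\ell=M^2$. Thus $\ell\le\Lg_r$. Lemmas~\ref{l.extrap} and~\ref{l.poly} give, for every realization of $\a$,
\begin{equation}\label{e.transfer}
\Bigl|Z-\sum_{S\ne\emptyset}c_SZ_S\Bigr|\le C,\qquad\sum_{S\ne\emptyset}|c_S|\le\Lg_r .
\end{equation}
The $c_S$ are deterministic. By (G1) and (G2), it is therefore enough to prove the assertion for $Z_S$, uniformly over $S\ne\emptyset$.

\step1 We show that $\E Z_S\le\Lg_rr^{d-2}$. If $r<\ell$, then $Z_S\le Cr^d\le C\ell^2r^{d-2}$. If $r\ge\ell$, a change of variables shows that $\ell^{-d}Z_S$ is the quantity $Z$ for the field $\a^S(\ell\,\cdot)$, the cube $\ell^{-1}\cu$, the cell $\ell^{-1}Q$ and the parameter $s/\ell$. Proposition~\ref{p.mean}, applied to the law of this field, gives $\E Z_S\le\Lg_r\ell^d(r/\ell)^{d-2}\le\Lg_rr^{d-2}$.

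\step2 We apply Talagrand's inequality to $F=Z_S^{1/2}$. Pick $j\in S$, and let $U_1,\dots,U_N$ be the intersections with $\cu$ of the blocks of $\R^d\setminus G_j$. By (P2), the restrictions $\omega_i=\a|_{U_i}$ are mutually independent. They determine $\a^S$ in $\cu$, and hence $F$.

By Lemma~\ref{l.apriori}(i), for every coefficient field we have $\|p+\nabla v_s\|_{U_i}\le C\ell^{d/2}r^{1-\gamma}$. Lemma~\ref{l.sens}, with the fixed matrix $\ahom^S$, then gives
\[
F(\omega)-F(\omega')\le C\ell^{d/2}r^{1-\gamma}\sum_i\|f_{\a^S}\|_{U_i}\mathbf 1_{\{\omega_i\ne\omega_i'\}},
\]
where $f_{\a^S}$ depends only on $\omega$ and $\sum_i\|f_{\a^S}\|_{U_i}^2\le C$. So~\eqref{e.Tal} holds with $\kappa=C\ell^{d/2}r^{1-\gamma}\le\Lg_rr^{1-\gamma}$. Lemma~\ref{l.square}, with $A=\Lg_rr^{d-2}$, completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.scale}]
The partition has $N\le C(R/r)^d$ cells. Let $Z(Q)$ be $X_s(Q)$ or $Y_s(Q)$, put $L_k=2^kL_0$, and write
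\[
\sum_QZ(Q)=\sum_QZ^{L_0}(Q)+\sum_{k\ge1}\sum_Q\bigl(Z^{L_k}(Q)-Z^{L_{k-1}}(Q)\bigr).
\]
By (P2), the terms at level $k\ge0$ can be split into at most $C(L_k/r)^d$ families of independent variables. Lemma~\ref{l.cell} applies to each $Z^{L_0}(Q)$. So (G3) places the first sum in $\G(\Lg_rR^{d/2}r^{-\gamma},\Lg_rr^{2-2\gamma})$. By~\eqref{e.loc}, (G1) and (G3), the sum at level $k\ge1$ is in $\G(CN^{1/2}L_k^{-d/2},0)$. We add the levels with (G2), and use $N^{1/2}\le CR^{d/2}r^{-1}$ and $\Lg_r\le Cr^{\gamma/2}$.

For $E_1=\sum_QV_1(Q)$ the argument is the same. In this case $r=1$ and the terms at level zero are bounded by $C$, so (G1) replaces Lemma~\ref{l.cell}.
\end{proof}

\section{Gaussian concentration and the central limit theorem}\label{s.conc}

Integrating Proposition~\ref{p.scale} over scales gives a Gaussian bound on $\Psi_{E_\infty}(\lambda)$ for small $\lambda$ only. For larger $\lambda$, we stop the integration at a scale depending on $\lambda$ and use~\eqref{e.remainder}. This inequality takes over the role played by subadditivity in~\cite[Section 5]{AKM1}.

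\subsection{Proof of Theorem~\ref{t.conc}}

We must show that
\begin{equation}\label{e.goal}
\Psi_{E_\infty}(\lambda)\le CR^d\lambda^2\qquad\text{for all }\lambda\in\R.
\end{equation}
By~\eqref{e.scales}, Proposition~\ref{p.scale} and (G2), for $1\le t\le R$ and $t\le t'\le\infty$,
\begin{equation}\label{e.increment}
E_t-E_{t'}\in\G\bigl(CR^{d/2}t^{-\delta},\ C(t'\wedge R)^{2-\delta}\bigr).
\end{equation}
Here we used
\[
\int_t^\infty(s\wedge R)^{2-\delta}\frac{ds}{s^3}\le Ct^{-\delta},\qquad\int_1^{t'}(s\wedge R)^{4-\delta}\frac{ds}{s^3}\le C(t'\wedge R)^{2-\delta}.
\]
Combining~\eqref{e.increment} with the bound on $E_1$, we get
\begin{equation}\label{e.Et}
E_t\in\G\bigl(CR^{d/2},C(t\wedge R)^{2-\delta}\bigr)\qquad\text{for all }t\in[1,\infty].
\end{equation}

Let $C_1$ be the constant in~\eqref{e.remainder}. Put $\lambda_t=c_1t^{\delta-2}$, with $c_1(d,\Lambda)>0$ small. If $|\lambda|\le\lambda_R$, then~\eqref{e.goal} follows from~\eqref{e.Et} with $t=\infty$. If $|\lambda|\ge\lambda_1$, it follows from $|E_\infty|\le CR^d$.

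In the remaining case, $|\lambda|=\lambda_t$ for some $t\in(1,R)$. By~\eqref{e.remainder},
\[
\lambda(E_\infty-\E E_\infty)\le\lambda(E_t-\E E_t)+C_1|\lambda|(Y_t-\E Y_t)+2C_1|\lambda|\,\E Y_t .
\]
The Cauchy--Schwarz inequality yields
\[
\Psi_{E_\infty}(\lambda)\le\tfrac12\Psi_{E_t}(2\lambda)+\tfrac12\Psi_{Y_t}(2C_1|\lambda|)+2C_1|\lambda|\,\E Y_t .
\]
For $c_1$ small enough, the first two terms are at most $CR^d\lambda^2$, by~\eqref{e.Et} and Proposition~\ref{p.scale}. By Proposition~\ref{p.mean},
\[
\E Y_t\le\Lg_tR^dt^{-2}\le CR^dt^{\delta-2}\le CR^d|\lambda|.
\]
This proves~\eqref{e.goal}. Replacing $\lambda$ by $\lambda R^{-d/2}$ gives the theorem.\qed

\subsection{Proof of Theorem~\ref{t.clt}}

We approximate both energies by the same finitely dependent sum. Fix $s\in[1,\infty)$ and an integer $\rho\ge2ds$. For $z\in\Z^d$, let $\xi_z$ be the integral of $\mathcal E_s[v]$ over $z+(0,1)^d$, where $v$ is the Dirichlet minimizer with parameter $s$ in the cube $z+(-\rho,\rho)^d$. The field $(\xi_z)$ is bounded, stationary and finitely dependent.

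Let $R\ge\rho$, and let $\mathcal Z$ be the set of $z$ for which $z+(0,1)^d$ meets $\cu$. Put $A_{s,\rho}=\sum_{z\in\mathcal Z}\xi_z$. By the central limit theorem for such fields (see, e.g.,~\cite{Bo}), as $R\to\infty$ the quantity $R^{-d}\var A_{s,\rho}$ tends to a limit $\Sigma_{s,\rho}^2$, and $R^{-d/2}(A_{s,\rho}-\E A_{s,\rho})$ tends in law to a centered normal variable with this variance.

For either boundary condition, write
\[
E_s-A_{s,\rho}=\sum_{z\in\mathcal Z}\Delta_z,\qquad\Delta_z:=\int_{\cu\cap(z+(0,1)^d)}\mathcal E_s[v_s]-\xi_z .
\]
By Lemma~\ref{l.apriori}, we always have $|\Delta_z|\le C_s$, and $|\Delta_z|\le C_se^{-c\rho/s}$ if $B_\rho(z)\subseteq\cu$. By the same lemma, replacing $\a$ by $I$ outside $B_t(z)$ changes $\Delta_z$ by at most $C_se^{-ct/s}$. So (P2) gives $|\cov(\Delta_z,\Delta_{z'})|\le C_se^{-c|z-z'|/s}$. We also have $|\cov(\Delta_z,\Delta_{z'})|\le C_s\sup|\Delta_z|$. Summing the geometric mean of these two bounds, we obtain
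\[
\var(E_s-A_{s,\rho})\le C_s\bigl(R^de^{-c\rho/s}+\rho R^{d-1}\bigr).
\]
By~\eqref{e.increment} and (G1), $\var(E_s-E_\infty)\le CR^ds^{-2\delta}$. Choosing first $s$ and then $\rho$ large, we find a sequence $(s_k,\rho_k)$ such that, for both boundary conditions,
\[
\limsup_{R\to\infty}R^{-d}\var(E_\infty-A_{s_k,\rho_k})\le k^{-2}.
\]
By the triangle inequality, $(\Sigma_{s_k,\rho_k})_k$ is a Cauchy sequence. Call its limit $\Sigma$. The last display shows that $R^{-d/2}(E_\infty-\E E_\infty)$ converges in law to a centered normal variable of variance $\Sigma^2$. It also shows that the difference between the Dirichlet and Neumann versions of this variable tends to zero in $L^2(\P)$.\qed

\section{The surface energy}\label{s.surface}

In this section $\cu=(0,R)^d$ with $R\in\N$, unless we say otherwise. The expected integral over $\cu$ of a strictly local density is a polynomial in $R$ once $R$ is large. Its coefficients correspond to the bulk, the faces, the edges and so on. We apply this observation at each scale, which avoids constructing boundary layers in a half-space.

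\subsection{Expansion at a single scale}

\begin{lemma}\label{l.expansion}
Let $s\in[1,\infty)$ and $f(R)=\E\|v_s\|^2$, or let $s=1$ and $f(R)=\E E_1$. There are numbers $\alpha_s$ and $\beta_s$, with $|\alpha_s|\le\Lg_s$ and $|\beta_s|\le\Lg_ss$, such that for all $R\in\N$,
\begin{equation}\label{e.expansion}
|f(R)-\alpha_sR^d-\beta_sR^{d-1}|\le\Lg_s\,s\,(s\wedge R)\,R^{d-2}.
\end{equation}
\end{lemma}

\begin{proof}
In both cases $|f(R)|\le\Lg_sR^d$, by Proposition~\ref{p.mean} or by the bound $|E_1|\le CR^d$. Write $f(R)=\sum_zf_z(R)$, where $f_z(R)$ is the contribution of the unit cube $z+(0,1)^d$, for $z\in\{0,\dots,R-1\}^d$.

\step1 We approximate $f$ by polynomials. Let $\rho\ge2ds$ be an integer, and let $R\ge2\rho+1$. For $k\in\{0,\dots,R-1\}$, define
\[
\pi(k)=\begin{cases}k&\text{if }k<\rho,\\ \rho&\text{if }\rho\le k<R-\rho,\\ k-R+2\rho+1&\text{if }k\ge R-\rho,\end{cases}
\]
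and apply $\pi$ to each coordinate of $z$. The cubes $(0,R)^d$ and $z-\pi(z)+(0,2\rho+1)^d$ have the same intersection with $B_\rho(z)$. By Lemma~\ref{l.apriori} and (P1),
\[
|f_z(R)-f_{\pi(z)}(2\rho+1)|\le Cs^{d+2}e^{-c\rho/s}.
\]
The right side is at most $C\rho^{-d-1}$ if $\rho\ge\rho_0:=\lceil Cs\log(2+s)\rceil$, with $C$ large. The number of $z$ with $\pi(z)=y$ is $(R-2\rho)^{\#\{i:\,y_i=\rho\}}$. Hence, for each integer $\rho\ge\rho_0$, there is a polynomial $P_\rho(R)=\sum_{k=0}^dc_{k,\rho}R^{d-k}$ such that
\begin{equation}\label{e.Prho}
|f(R)-P_\rho(R)|\le CR^d\rho^{-d-1}\qquad\text{for all integers }R\ge2\rho+1.
\end{equation}

\step2 We estimate the coefficients. Suppose that a polynomial of degree at most $d$ is bounded by $A\rho^d$ at the points $5\rho,6\rho,\dots,(d+5)\rho$. By Lagrange interpolation, its coefficient of $R^{d-k}$ is then bounded by $CA\rho^k$. We apply this to $P_{\rho_0}$ and to $P_{2\rho}-P_\rho$, and find
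\[
|c_{k,\rho_0}|\le\Lg_s\rho_0^k,\qquad|c_{k,2\rho}-c_{k,\rho}|\le C\rho^{k-d-1}.
\]
Along $\rho=2^j\rho_0$, the coefficients therefore converge to limits $c_k$, with $|c_k-c_{k,\rho}|\le C\rho^{k-d-1}$ and $|c_k|\le\Lg_ss^k$. Set $\alpha_s=c_0$ and $\beta_s=c_1$.

If $R\ge3\rho_0$, choose $\rho=2^j\rho_0$ with $3\rho\le R<6\rho$. Then~\eqref{e.Prho} gives $|f(R)-\sum_kc_kR^{d-k}|\le C$. The terms with $k\ge2$ total at most $\Lg_ss^2R^{d-2}$, and~\eqref{e.expansion} follows. If $R<3\rho_0$, then $R\le\Lg_s(s\wedge R)$, and each of the three terms on the left of~\eqref{e.expansion} is bounded by the right side.
\end{proof}

\subsection{Proof of Theorem~\ref{t.surface}}
\mbox{}

\step1 We prove~\eqref{e.surface}. By~\eqref{e.scales},
\[
\E E_\infty=\E E_1-\int_1^\infty\E\|v_s\|^2\,\frac{ds}{s^3}.
\]
Insert Lemma~\ref{l.expansion}. The coefficients $\alpha_s$ and $\beta_s$ are measurable in $s$, being limits as $R\to\infty$ of measurable functions. Moreover,
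\[
\int_1^\infty(|\alpha_s|+|\beta_s|)\frac{ds}{s^3}\le C,\qquad\int_1^\infty\Lg_s\,(s\wedge R)\frac{ds}{s^2}\le\Lg_R .
\]
So there are $\alpha$ and $\beta$, with $|\beta|\le C$, such that
\begin{equation}\label{e.twoterm}
|\E E_\infty-\alpha R^d-\beta R^{d-1}|\le\Lg_RR^{d-2}.
\end{equation}
By~\eqref{e.AKM}, $\alpha=\frac12p\cdot\ahom p$ for both boundary conditions. The number $\beta$ is the limit of $R^{1-d}(\E E_\infty-\alpha R^d)$, so it is a quadratic form in $p$. We write it as $\frac12p\cdot\mathbf bp$ in the Dirichlet case, and as $-\frac12q\cdot\mathbf b_*q$, with $q=\ahom p$, in the Neumann case.

\step2 We prove~\eqref{e.bias}. Let $\cu\in\mathcal C$ be arbitrary, and let $\cu'\subseteq\cu$ be a cube of side $\lfloor R\rfloor$. Use the superscripts $D$ and $N$ for the two boundary conditions. Restricting the Neumann minimizer to $\cu'$, and extending the Dirichlet minimizer of $\cu'$ by zero, we find
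\[
E_\infty^N(\cu')-CR^{d-1}\le E_\infty^N(\cu)\le E_\infty^D(\cu)\le E_\infty^D(\cu')+CR^{d-1}.
\]
Now apply~\eqref{e.twoterm}, for a translate of $\P$, to $\cu'$.

\step3 We determine the sign of $\beta$. Return to $\cu=(0,R)^d$, and put $\theta=v_\infty-\phi$. Then
\[
E_\infty=\int_\cu\bigl(\mathcal E_\infty[\phi]+\g\cdot\nabla\theta+\tfrac12\nabla\theta\cdot\a\nabla\theta\bigr).
\]
By~\eqref{e.meanzero}, the first term has expectation $\frac12p\cdot\ahom p\,R^d$. In the Dirichlet case, $\int_\cu\g\cdot\nabla\theta=-\int_\cu\g\cdot\nabla\phi$ has expectation zero. In the Neumann case,~\eqref{e.EL} reads
\begin{equation}\label{e.thetaN}
\int_\cu(\g+\a\nabla\theta)\cdot\nabla\xi=0\qquad\text{for all }\xi\in H^1(\cu),
\end{equation}
and we take $\xi=\theta$. Thus
\begin{equation}\label{e.sign}
\E E_\infty-\tfrac12p\cdot\ahom p\,R^d=\pm\frac12\E\int_\cu\nabla\theta\cdot\a\nabla\theta,
\end{equation}
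with the plus sign in the Dirichlet case and the minus sign in the Neumann case. Hence $\mathbf b,\mathbf b_*\ge0$.

\step4 Suppose that $\beta=0$. Then $R^{1-d}\E\|\nabla\theta\|^2\to0$ by~\eqref{e.sign}. We show that $\nabla\theta=0$ almost surely for every $R\in\N$. By~\eqref{e.sign}, this finishes the proof.

Fix $i\in\{1,\dots,d\}$ and $k\in\N$, and let $U=(-k,k)^d\cap\{x_i>0\}$. For large $R$, the cube $\cu$ contains at least $c_kR^{d-1}$ disjoint translates $z+U$, with $z\in\Z^d$ and $z_i=0$.

In the Dirichlet case, let $\omega_z$ be the squared $L^2$ distance from $\phi$ to the constants on the face $(z+\partial U)\cap\{x_i=0\}$. On that face $\phi=-\theta$. The trace and Poincar\'e inequalities give $\omega_z\le C_k\|\nabla\theta\|_{z+U}^2$. Summing over $z$ and using stationarity, we get
\[
\E\omega_0\le C_kR^{1-d}\,\E\|\nabla\theta\|^2\longrightarrow0 .
\]
Hence, almost surely, $\phi$ is constant on each hyperplane $\{x_i=n\}$, $n\in\Z$. Since $\phi$ is continuous and the union of these hyperplanes is connected, the constants agree. So $\theta$ is constant on the boundary of every lattice cube, and $\nabla\theta=0$.

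In the Neumann case, fix $\psi\in C_c^\infty((-k,k)^d)$ and let $\omega_z=(\int_{z+U}\g\cdot\nabla\psi(\cdot-z))^2$. By~\eqref{e.thetaN}, $\omega_z\le C_\psi\|\nabla\theta\|^2_{z+U}$, and as before $\E\omega_0=0$. By stationarity and separability, almost surely $\int_{\{x_i>n\}}\g\cdot\nabla\psi=0$ for all $i$, $n\in\Z$ and $\psi\in C_c^\infty(\R^d)$. The same holds on $\{x_i<n\}$, since $\nabla\cdot\g=0$. By a partition of unity, $\int_\cu\g\cdot\nabla\xi=0$ for all smooth $\xi$ vanishing near the $(d-2)$-dimensional edges of $\cu$. These edges have zero capacity, so such $\xi$ are dense in $H^1(\cu)$. Now~\eqref{e.thetaN} gives $\nabla\theta=0$.\qed

\begin{remark}[Sharpness]\label{r.sharp}
Let $\a=a_zI$ on $z+[0,1)^d$, where the $a_z$ are independent and uniform on $\{1,\Lambda\}$, and let $|p|=1$. The field $\a p$ is not divergence-free, so $\nabla\phi\ne0$. Since $\a$ is constant on the unit cube,~\eqref{e.meanzero} gives
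\[
\E\,\nu((0,1)^d,p)-\tfrac12p\cdot\ahom p=\frac12\E\int_{(0,1)^d}\nabla\phi\cdot\a\nabla\phi>0.
\]
By Theorem~\ref{t.surface}, $\mathbf b$ is positive definite.

Next, let $v^+$ and $v^-$ be the Dirichlet minimizers in $(0,R)^d$ with $a_z$ set to $\Lambda$ and to $1$. Let $D_z$ be the difference of the two values of $E_\infty$, and put $Q_z=z+(0,1)^d$. Using $v^+$ as a competitor gives $D_z\ge\frac12(\Lambda-1)\|p+\nabla v^+\|_{Q_z}^2$. The energy estimate gives $\|\nabla(v^+-v^-)\|\le(\Lambda-1)\|p+\nabla v^+\|_{Q_z}$. Hence $D_z\ge c\|p+\nabla v_\infty\|_{Q_z}^2$, and so $\sum_zD_z\ge cR^d$. By Bessel's inequality, $\var E_\infty\ge\frac14\sum_z(\E D_z)^2\ge cR^d$. Thus $\Sigma>0$ in the proof of Theorem~\ref{t.clt}.
\end{remark}

\end{document}
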